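\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\coh}{\operatorname{\mathsf{coh}}}
\newcommand{\cohproj}{\operatorname{\mathsf{cohproj}}}
\newcommand{\md}{\operatorname{\mathsf{mod}}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
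\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}

\numberwithin{equation}{section}

\begin{document}

\title{Finite morphisms between noncommutative projective curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} Primary 14A22; Secondary 16S38, 16G20}

\begin{abstract}
Let $B$ be a coherent connected graded $\mathbb{C}$-algebra such that $\cohproj B$ is connected, Hom-finite and satisfies Serre duality in dimension one. We list all categories which arise in this way, with no noetherian hypothesis. We then prove that one of these curves admits a finite morphism to another if and only if their growth rates have a common power, and that the possible growth rates are, up to powers, $1$ and the bi-Perron units. As an application, we determine all smooth curves which are finite over Piontkovski's noncommutative projective lines.
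\end{abstract}

\maketitle

\section{Introduction}
Every smooth projective curve over $k=\mathbb{C}$ is a finite cover of $\PP^1$. This remains true in noetherian noncommutative geometry, because there a smooth projective curve is a hereditary order on a commutative one \cite{AS}, \cite{RV}. New curves appear once coordinate rings are only required to be coherent. Examples are Piontkovski's projective lines $\PP^1_d$ for $d \geq 3$ \cite{Pi} and Polishchuk's elliptic curves $\sC^\theta$ \cite{Po2}. Their coordinate rings grow exponentially and they have no simple objects, so there are no divisors with which to build maps. Chan and Nyman \cite{CN} showed that helices can take the place of linear systems, and obtained a double cover $\sC^{\theta_d} \to \PP^1_d$ for each $d \geq 3$. They also proposed helices on commutative curves of higher genus as a source of further coherent curves. Their work raises two basic questions: which curves exist, and when does one cover another?

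In this paper we answer both questions for smooth curves. By a {\it smooth curve} we mean a nonzero, connected, Hom-finite, $k$-linear abelian category $\sX$ with an autoequivalence $\tau$ and natural isomorphisms
\begin{equation} \label{eqn.serre}
\Ext^1(M,N) \cong \Hom(N,\tau M)^*.
\end{equation}
We call it {\it projective} if it is equivalent to $\cohproj B$ for a finitely generated, connected graded, right coherent algebra $B$. A {\it finite morphism} $f:\sX \to \sY$ is an adjoint pair $(f^*,f_*)$ of exact, faithful, $k$-linear functors $f^*:\sY \to \sX$ and $f_*:\sX \to \sY$. This is the usual notion of a map of noncommutative spaces \cite{Sm}, required to be affine and faithfully flat and to preserve coherence. The covers in \cite{CN} are of this kind.

\begin{theorem} \label{thm.list}
The smooth projective curves are exactly the following.
\begin{enumerate}
\item The categories $\coh \mathbb{X}$, where $\mathbb{X}$ is a commutative smooth projective curve with finitely many orbifold points.
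\item The categories $\sC^\theta(E,G)$, where $E$ is an elliptic curve, $G$ is a group of automorphisms of $E$ fixing the origin, and $\theta$ is a real quadratic irrationality.
\item The categories $\sH^-(Q)$ and $\sH^+(Q)$, where $Q$ is a connected wild acyclic quiver.
\end{enumerate}
\end{theorem}

These categories are defined in Section \ref{sec.curves}. The sign in (3) is that of the canonical class, and $\PP^1_d$ is $\sH^-$ of the $d$-Kronecker quiver. Define the {\it growth rate} $\rho(\sX)$ to be $1$ in case (1), the fundamental unit of $\QQ(\theta)$ in case (2), and the spectral radius $\rho(Q)$ of the Coxeter transformation in case (3). In each case $\sX$ has a coordinate ring $B$ for which $\lim (\dim B_n)^{1/n}$ is a power of $\rho(\sX)$. We say that real numbers $\lambda, \mu \geq 1$ are {\it commensurable} if $\lambda^a=\mu^b$ for some integers $a,b \geq 1$. We call an algebraic unit $\lambda>1$ {\it bi-Perron} if each of its conjugates other than $\lambda^{\pm 1}$ has modulus strictly between $\lambda^{-1}$ and $\lambda$. Our main result is the following.

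\begin{theorem} \label{thm.main}
Let $\sX$ and $\sY$ be smooth projective curves.
\begin{enumerate}
\item There is a finite morphism $\sX \to \sY$ if and only if $\rho(\sX)$ and $\rho(\sY)$ are commensurable.
\item The number $\rho(\sX)$ is $1$ or a bi-Perron unit, and every bi-Perron unit has a power of this form.
\end{enumerate}
\end{theorem}

Thus the single class of noetherian curves is joined by infinitely many others, and one real number, taken up to powers, distinguishes them. The first part is reminiscent of Parry's theorem that entropy classifies irreducible shifts of finite type up to finite equivalence \cite{Pa}.

Theorem \ref{thm.list} rests on van Roosmalen's derived classification of numerically finite hereditary categories \cite{vR}. To apply it we prove that projective curves are numerically finite, and we then decide which hearts are projective. Projectivity is due to Polishchuk for $\sC^\theta$ \cite{Po2} and to Minamoto for $\sH^-(Q)$ \cite{Mi}.

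The morphisms in Theorem \ref{thm.main} are obtained in two steps. First, we allow helices to be indexed by the repetition of an arbitrary quiver $Z$, the case of the Kronecker quiver being that of \cite{CN}. If $Z$ is {\it thick} (Definition \ref{defn.thick}) and has a suitable growth rate, then very general $Q$-modules can be assembled into such a helix. Second, we construct thick quivers in every commensurability class. Bipartite quivers cannot suffice here. By a theorem of Liechti and Pankau \cite{LP}, their growth rates are, up to powers, just the bi-Perron units whose conjugates are all real or of modulus one. We use quivers with three layers instead.

In the last section we return to the setting of \cite{CN}. Projectivity is not assumed in the next statement.

\begin{cor} \label{cor.lines}
Let $d \geq 3$ and $\mathbb{F}=\QQ(\sqrt{d^2-4})$. The smooth curves which admit a finite morphism to $\PP^1_d$ are exactly the $\sC^\theta(E,G)$ with $\theta \in \mathbb{F} \setminus \QQ$ and the $\sH^\pm(Q)$ with $\rho(Q) \in \mathbb{F}$.
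\end{cor}

In particular, $\PP^1_d$ has smooth covers with ample canonical class, but no smooth cover of $\PP^1_d$ is derived equivalent to a commutative curve of genus at least two. Moreover, some curves cover no line at all. An example is $\sH^-(Q)$ for the tree $T_{2,3,7}$, whose growth rate is Lehmer's number, of degree ten. We do not treat singular curves. As in \cite{CN}, our morphisms come from homomorphisms of $\ZZ$-algebras, and we do not claim that they come from graded algebras.

\section{Curves and finite morphisms} \label{sec.curves}
In this section we record the formal properties of finite morphisms and introduce the curves in Theorem \ref{thm.list}. A smooth curve $\sX$ is hereditary, every object of $D^b(\sX)$ is a sum of shifts of objects of $\sX$, and $\tau[1]$ is a Serre functor \cite{RV}. We write $\chi$ for the Euler form, and $\sX \sim \sY$ if there is a finite morphism $\sX \to \sY$.

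\begin{lemma} \label{lemma.equiv}
The relation $\sim$ is an equivalence relation on smooth curves, and $\sX \sim \sY$ implies $\sX^{op} \sim \sY^{op}$.
\end{lemma}

\begin{proof}
Finite morphisms compose. If $f$ is finite, exactness gives $\Ext^1(f^*N,M) \cong \Ext^1(N,f_*M)$. By (\ref{eqn.serre}), $\tau f^* \tau^{-1}$ is therefore right adjoint to $f_*$, and this pair is a finite morphism $\sY \to \sX$. Finally, passing to opposite categories interchanges left and right adjoints.
\end{proof}

For a commutative cover $\pi:X \to Y$, the reversed morphism corresponds to the inclusion of $\pi_*\cO_X$ in the split Azumaya algebra $\mathcal{E}nd(\pi_*\cO_X)$.

A sequence $(L_i)_{i \in \ZZ}$ in $\sX$ is {\it ample} if it has two properties. Each epimorphism stays surjective under $\Hom(L_i,-)$ for $i \ll 0$, and, for every $m$, each object is a quotient of a finite sum of objects $L_i$ with $i \leq m$. In this case the orbit algebra $\bigoplus_{i \leq j} \Hom(L_i,L_j)$, with its diagonal replaced by $k$, is coherent and its $\cohproj$ is $\sX$ \cite[Proposition 2.3, Theorem 2.4]{Po1}. If $L_i=\cO(i):=\sigma^i\cO$ for an autoequivalence $\sigma$, this algebra comes from a finitely generated graded algebra, and $\sX$ is projective.

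Let $f:\sX \to \sY$ be finite. Since $f_*$ is faithful, $f^*f_*M \to M$ is always an epimorphism, and it follows that $f^*$ preserves ample sequences. So if $\sY$ has an ample sequence, then $f_*$ is restriction along a homomorphism of orbit algebras, as in \cite{CN}.

\begin{lemma} \label{lemma.ample}
Suppose there is an exact sequence $0 \to \cO \to \cO(1)^N \to C \to 0$ in $\sX$. Suppose also that for each $M \neq 0$ and all $n \gg 0$,
$$
\Ext^1(\cO(-n),M)=\Ext^1(C(-n),M)=0 \quad \text{and} \quad \Hom(\cO(-n),M) \neq 0.
$$
Then $(\cO(i))_{i \in \ZZ}$ is ample.
\end{lemma}

\begin{proof}
Only generation needs proof. Let $M_n \subset M$ be the sum of the images of all maps $\cO(-n) \to M$. For large $n$ each such map extends to $\cO(1-n)^N$, so $M_n \subset M_{n-1}$. Fix a large $m$. For $n \gg m$ we have $M_n \subset M_m$ and $\Ext^1(\cO(-n),M_m)=0$, so $\Hom(\cO(-n),M/M_m)=0$. Hence $M=M_m$.
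\end{proof}

\begin{example} \label{example.elliptic}
Let $E$ be an elliptic curve with origin $o$, and let $G \subset \operatorname{Aut}(E,o)$. The categories $\coh^G E$ of equivariant sheaves are exactly the $\coh \mathbb{X}$ with $\deg \omega_{\mathbb{X}}=0$ \cite{GL}. We take ranks, degrees and slopes on $E$. Indecomposable objects are semistable. For irrational $\theta$, let $\sC^\theta(E,G)$ be the additive hull of the indecomposables $M$ of slope $>\theta$ and the shifts $M[1]$ of those of slope $<\theta$ \cite{Po2}, \cite{Po3}. It is a $\tau$-stable tilt of $\coh^G E$, hence a smooth curve. The function $\deg - \theta \rk$ is positive on its nonzero objects. We omit $G$ when it is trivial. If $L_n$ are stable bundles whose slopes decrease to $\theta$, then for $0 \neq M \in \sC^\theta(E)$,
\begin{equation} \label{eqn.ellvan}
\Ext^1(L_n,M)=0 \neq \Hom(L_n,M) \quad \text{for } n \gg 0.
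\end{equation}

The spherical twists in $\cO_E$ and $\cO_o$ \cite{ST} have equivariant kernels. They therefore act on $D^b(\coh^G E)$, compatibly with induction and restriction. The group they generate acts on rank and degree through $SL_2(\ZZ)$, and an element with M\"obius transformation $g$ carries $\sC^\theta$ to a shift of $\sC^{g\theta}$.
\end{example}

\begin{example} \label{example.quiver}
Let $Q$ be a connected wild acyclic quiver. Let $\cR$ be the class of regular modules. Let $\cV$ be the class of objects $\tau^n P$ of $D^b(\md kQ)$, where $n \in \ZZ$ and $P$ is indecomposable projective. We define $\sH^-(Q)$ to be the additive hull of $\cV \cup \cR$, and $\sH^+(Q)$ that of $\cR \cup \cV[1]$. Both are $\tau$-stable tilts of $\md kQ$, hence smooth curves, and $\sH^-(Q)^{op} \simeq \sH^+(Q^{op})$. For the $d$-Kronecker quiver, $\sH^-(Q) \simeq \PP^1_d$ \cite{Pi}, \cite{Mi}.
\end{example}

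We use the following facts about wild quivers, from \cite{Ri}, \cite{PT} and \cite{Ta}; see also \cite{Ke}. Let $\Phi$ be the action of $\tau$ on $K=K_0(kQ)$. Its spectral radius $\rho>1$ and $\rho^{-1}$ are simple eigenvalues, and all other eigenvalues have modulus strictly between them. In particular $\rho$ is a bi-Perron unit. There are eigenvectors $\Phi x=\rho x$ and $\Phi y=\rho^{-1}y$ with positive coordinates and $\chi(y,x)=1$. Put $p=\chi(y,-)$ and $q=\chi(-,x)$, so that
$$
\alpha=p(\alpha)x+q(\alpha)y+w \quad \text{for } \alpha \in K_\RR,
$$
with $w$ in the sum $W$ of the remaining generalized eigenspaces. Then $p<0<q$ on nonzero preprojective modules, $q<0<p$ on nonzero preinjective modules, and $p,q>0$ on nonzero regular modules. Hence $q$ is positive on nonzero objects of $\sH^-(Q)$, and $p$ on those of $\sH^+(Q)$.

\begin{lemma} \label{lemma.regular}
If $a,b>0$, then every rational class sufficiently near $ax+by$ has a positive multiple which is the class of a regular module.
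\end{lemma}

\begin{proof}
Since $|\Phi^n w|=O(\rho^{|n|}|w|)$, such a class has an integral multiple $\alpha$ for which all $\Phi^n\alpha$, $n \in \ZZ$, have positive coordinates. Thus $\chi(P,\alpha)>0$ and $\chi(\alpha,I)>0$ for all indecomposable preprojectives $P$ and preinjectives $I$. Take $M$ of class $\alpha$ whose orbit has maximal dimension. Then $\Ext^1(M',M'')=0$ whenever $M=M' \oplus M''$ \cite[\S 3]{CB}. An indecomposable preprojective summand $P$ would satisfy $\Hom(\tau^{-1}P,M)=\Ext^1(M,P)^*=0$, contradicting $\chi(\tau^{-1}P,\alpha)>0$. Preinjective summands are excluded dually.
\end{proof}

\begin{lemma} \label{lemma.rank}
Let $\ell$ be an additive real function which is nonnegative on objects of $\sH^-(Q)$. Then $\ell$ is a multiple of $q$.
\end{lemma}

\begin{proof}
We have $\rho^{-n}\Phi^n[M] \to p(M)x$, and $p$ takes both signs on $\sH^-(Q)$, so $\ell(x)=0$. By Lemma \ref{lemma.regular}, $\ell(\Phi^n(x+y \pm w)) \geq 0$ for all $n$ and all small $w \in W$. Hence $|\ell(\Phi^n w)| \leq C\rho^{-n}|w|$ on $W$ for some constant $C$. Replacing $w$ by $\Phi^{-n}w$ and letting $n \to \infty$ gives $\ell(w)=0$.
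\end{proof}

\begin{cor} \label{cor.rank}
Let $f:\sX \to \sH^-(Q)$ be finite, and let $\ell \neq 0$ be an additive function which is nonnegative on objects of $\sX$. Then $\ell \circ f^*$ is a positive multiple of $q$. In particular, $\ell$ is not integer valued.
\end{cor}

\begin{proof}
Each $M$ is a quotient of $f^*f_*M$, so $\ell \circ f^* \neq 0$. For the last claim, note that $q$ takes arbitrarily small positive values.
\end{proof}

\section{Helices}
In this section we show that helices define finite morphisms, and we construct helices of regular modules. Throughout, $Q$ and $Z$ are connected wild acyclic quivers, and $\rho,\Phi,x,y,p,q$ refer to $Q$.

We index the class $\cV$ of $Z$ by the vertices $z$ of the repetition quiver $\ZZ Z$, so that arrows $z \to u$ correspond to irreducible maps $P_z \to P_u$. Define $z^+$ by $P_{z^+}=\tau^{-1}P_z$. We write $z \ll 0$ to mean that $P_z=\tau^nP$ with $P$ projective and $n \gg 0$. For $N \in \sH^-(Z)$ and $z \ll 0$ we have $\Hom(N,P_z)=0$, and so also $\Ext^1(P_z,N)=0$. Each slice of $\ZZ Z$ is a tilting object with hereditary endomorphism algebra. Therefore every sufficiently negative slice gives an exact sequence
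\begin{equation} \label{eqn.res}
0 \to T_1 \to T_0 \to N \to 0
\end{equation}
in which $T_0$ and $T_1$ are sums of objects of the slice.

\begin{definition}
A {\it $Z$-helix} in an abelian category is a representation $L$ of $\ZZ Z$ such that every mesh
$$
0 \to L_z \to \bigoplus_{z \to u} L_u \to L_{z^+} \to 0
$$
is exact. The sum is over the arrows starting at $z$.
\end{definition}

For the Kronecker quiver, the meshes are the Euler sequences of \cite{CN}.

\begin{prop} \label{prop.helixmap}
Let $\sX$ be $\sH^+(Q)$ or $\sC^\theta(E)$. Let $L$ be a $Z$-helix in $\md kQ$, respectively $\coh E$, whose terms lie in $\sX$. Suppose that for each nonzero $M \in \sX$,
\begin{equation} \label{eqn.van}
\Ext^1(L_z,M)=0 \neq \Hom(L_z,M) \quad \text{for } z \ll 0.
\end{equation}
Then there is a finite morphism $f:\sX \to \sH^-(Z)$ with $f^*P_z \cong L_z$.
\end{prop}

\begin{proof}
The algebra $kZ$ acts on $L_Z=\bigoplus_{z \in Z} L_z$. This gives adjoint triangulated functors $f^*=-\otimes^{\mathbf{L}}_{kZ} L_Z$ and $f_*=\mathbf{R}\Hom(L_Z,-)$. The meshes of $\ZZ Z$ give exact triangles of the objects $P_z$. Applying $f^*$ to them one at a time, in both directions from $Z$, identifies the diagram $f^*P$ with $L$.

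Let $0 \neq M \in \sX$. For $z \ll 0$, the space $\Hom(P_z,f_*M[i])=\Hom(L_z,M[i])$ is nonzero exactly when $i=0$. Applying (\ref{eqn.res}) to the cohomology objects of $f_*M$, we see that $f_*M$ is a nonzero object of $\sH^-(Z)$.

Let $N \in \sH^-(Z)$. By (\ref{eqn.res}), $f^*N$ is the cone of a map $f^*T_1 \to f^*T_0$ in $\sX$. The kernel $M$ of this map is a cohomology object of $f^*N$, so it does not depend on the slice. But $\Hom(M,L_z)=\Ext^1(L_z,\tau M)^*=0$ for $z \ll 0$. Thus $M=0$ and $f^*N \in \sX$.

Both functors therefore restrict to exact functors between the curves, and $f_*$ is faithful. Finally, $\sX$ carries an additive function which is positive on nonzero objects. Its composite with $f^*$ is not zero, so by Lemma \ref{lemma.rank} it is positive on nonzero objects. Hence $f^*$ is faithful.
\end{proof}

To construct helices we need uniform vanishing statements for regular $Q$-modules. Let $\cT$ be the class of modules all of whose nonzero quotients satisfy $p>q$. Let $\cF$ be the class of modules all of whose nonzero submodules satisfy $p<q$. Then $\Hom(\cT,\cF)=0$, and both classes are closed under direct sums. Membership in either class is an open condition in families, because quiver Grassmannians are proper. Regularity is also open, since only finitely many preprojective or preinjective indecomposables can be summands of a module of a given class.

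If $R$ is regular, then $\tau^nR \in \cT$ and $\tau^{-n}R \in \cF$ for $n \gg 0$. Indeed, an indecomposable quotient $N$ of $\tau^nR$ is preinjective or regular. In the first case $p(N)>0>q(N)$. In the second case $\tau^{-n}N$ is a quotient of $R$, so its class lies in a fixed finite set, while $\tau^n$ multiplies $p/q$ by $\rho^{2n}$. The other assertion is dual.

By Lemma \ref{lemma.regular} and compactness, there are regular modules $R_1,\dots,R_r$ whose classes generate a cone with interior
$$
\cK_0 \supset \{ax+by : b>0, \ 1 \leq a/b \leq \rho^2\}.
$$
Put $\cK_j=\Phi^j\cK_0$. Choose $n_0 \geq 0$ such that $\tau^nR_i \in \cT$ and $\tau^{-n}R_i \in \cF$ for all $i$ and all $n \geq n_0$, and put $h=2n_0+1$. We say that a module $M$ {\it has level $j$} if it is regular and
$$
\tau^{n-j}M \in \cT \quad \text{and} \quad \tau^{-n-j}M \in \cF \quad \text{for all } n \geq n_0.
$$
We say that a class in $K$ has level $j$ if it is a sum of classes $\Phi^j[R_i]$. Every rational point of $\cK_j$ has a positive multiple of level $j$. Having level $j$ amounts to countably many open conditions on a module, so a very general module whose class has level $j$ has level $j$.

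\begin{lemma} \label{lemma.levels}
Suppose $j-i \geq h$.
\begin{enumerate}
\item If $A$ has level $i$ and $C$ has level $j$, then $\Ext^1(A,C)=0$.
\item If the classes $\alpha$ and $\gamma$ have levels $i$ and $j$, then a very general module of class $\alpha+\gamma$ has a submodule of class $\alpha$ and level $i$ with quotient of level $j$.
\item Let $M \in \sH^+(Q)$. Then $\Ext^1(A,M)=0$ for all $A$ of sufficiently negative level. If $R$ is regular, then $\Ext^1(\tau^{-n}R,M)=0$ for $n \gg 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the functor $\tau^{-i-1-n_0}$ takes $C$ into $\cT$ and $\tau A$ into $\cF$, so $\Hom(C,\tau A)=0$. The same argument proves (3) for regular $M$. For $M \in \cV[1]$, there are no nonzero maps from $M$ to regular modules.

For (2), let $S$ be the affine space of modules in block triangular form, with submodule of class $\alpha$ and quotient of class $\gamma$. At a very general point of $S$ these have levels $i$ and $j$. Schofield's theorem \cite[Theorem 3.3]{Sc} says that if $\Ext^1(A,C)=0$ for some modules of classes $\alpha$ and $\gamma$, then every module of class $\alpha+\gamma$ has a submodule of class $\alpha$. By (1), the irreducible variety $GL(\alpha+\gamma) \times S$ therefore dominates the variety of modules of class $\alpha+\gamma$. A very general fibre contains a point with the required levels.
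\end{proof}

\begin{definition} \label{defn.thick}
Let $\kappa>1$. We say $Z$ is {\it $\kappa$-thick} if there are positive functions $a,b$ on the vertices of $\ZZ Z$, additive on meshes, such that
$$
a(z^+)=\rho(Z)a(z), \qquad b(z^+)=\rho(Z)^{-1}b(z),
$$
and $a/b$ increases by a factor of at least $\kappa$ along every arrow.
\end{definition}

\begin{theorem} \label{thm.helix}
If $Z$ is $\rho^{2h}$-thick and $\rho(Z)=\rho^e$ for a positive integer $e$, then there is a finite morphism $\sH^+(Q) \to \sH^-(Z)$.
\end{theorem}

\begin{proof}
We first choose the classes of the helix. Put $c_0(z)=a(z)x+b(z)y$, and let $j(z)$ be the integer part of $\log_{\rho^2}(a(z)/b(z))$. Then $c_0(z) \in \cK_{j(z)}$ and $j(z^+)=j(z)+e$, and $j$ increases by at least $h$ along each arrow. For an arrow $z \to u$ we can write
$$
c_0(u)=s_{zu}c_0(z)+s'_{zu}c_0(z^+) \quad \text{with } s_{zu},s'_{zu}>0.
$$
Additivity gives $\sum_{z \to u}s_{zu}=1$.

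The $K_\RR$-valued functions $c$ which are additive on meshes and satisfy $c(z^+)=\Phi^ec(z)$ form a finite-dimensional space defined over $\QQ$. It contains $c_0$, and we choose a rational point $c$ near $c_0$. We also replace the $s_{zu}$ by nearby rational numbers, keeping their sums and their periodicity. Set $\alpha_{zu}=s_{zu}c(z)$ and $\gamma_{zu}=c(u)-\alpha_{zu}$, so that
\begin{equation} \label{eqn.split}
\sum_{z \to u}\alpha_{zu}=c(z), \qquad \sum_{z \to u}\gamma_{zu}=c(z^+).
\end{equation}
There are finitely many meshes up to translation, and the cones $\cK_j$ are open. We may thus assume that $c(z),\alpha_{zu} \in \cK_{j(z)}$ and $\gamma_{zu} \in \cK_{j(z^+)}$. After multiplying $c$ by a positive integer, these classes have the corresponding levels.

Next, exhaust $\ZZ Z$ by slices $\Sigma_i$, $i \in \ZZ$, where $\Sigma_{i+1}$ is obtained from $\Sigma_i$ by replacing a source $z$ by $z^+$. Let $\cM_i$ be the variety of representations $L$ of $\Sigma_i$ in $\md kQ$, on fixed vector spaces, such that each $L_u$ is regular of class $c(u)$ and $\Ext^1(L_u,L_{u'})=0$ for each arrow $u \to u'$. The spaces $\Hom(L_u,L_{u'})$ then have constant dimension. So $\cM_i$ is a vector bundle over an open subset of an affine space. This subset is nonempty by Lemma \ref{lemma.levels}(1), and hence $\cM_i$ is irreducible.

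Let $\cW_i$ be the variety of representations of $\Sigma_i \cup \Sigma_{i+1}$ which restrict to points of $\cM_i$ and $\cM_{i+1}$ and make the mesh at $z$ exact. Either end of this mesh is determined by the rest, up to a choice of bases. Thus $\cW_i$ is a principal bundle over an open subset of $\cM_i$, and also over an open subset of $\cM_{i+1}$.

We claim that $\cW_i$ is nonempty. Choose very general modules $L_u$ for $u \in \Sigma_i \setminus \{z\}$. For each arrow $z \to u$, Lemma \ref{lemma.levels}(2) provides an exact sequence $0 \to A_u \to L_u \to C_u \to 0$, whose ends have classes $\alpha_{zu},\gamma_{zu}$ and levels $j(z),j(z^+)$. By (\ref{eqn.split}), the direct sum of these sequences is an exact mesh with the correct classes and levels. Put zero maps on all other arrows. The conditions on $\Ext^1$ hold by Lemma \ref{lemma.levels}(1), which proves the claim.

It follows by induction that, for each $n$, the points of $\cM_0$ which extend through $\cW_{-n},\dots,\cW_{n}$ form a dense open set. The extension is unique up to isomorphism. The same induction shows that a nonempty open condition on the isomorphism class of one $L_z$ imposes a dense open condition on $\cM_0$. As $k$ is uncountable, a very general point of $\cM_0$ extends to a $Z$-helix in which each $L_z$ has level $j(z)$.

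It remains to check (\ref{eqn.van}). The vanishing is Lemma \ref{lemma.levels}(3). The nonvanishing follows from
\begin{equation} \label{eqn.limit}
\rho^{-n}\chi(\Phi^{-n}[R],M) \longrightarrow q(R)p(M)>0,
\end{equation}
which holds for nonzero $R \in \cR$ and $M \in \sH^+(Q)$. Now apply Proposition \ref{prop.helixmap}.
\end{proof}

\section{Thick quivers}
In this section we construct the quivers needed for Theorem \ref{thm.helix}. The use of lattice points in a cone goes back to Lind's realization of Perron numbers \cite{Li}. The additional difficulty here is that each arrow of $\ZZ Z$ belongs to two meshes.

\begin{theorem} \label{thm.thick}
Let $\lambda$ be a bi-Perron unit and let $\kappa>1$. For every sufficiently large $m$ there is a $\kappa$-thick, connected, wild acyclic quiver $Z$ with $\rho(Z)=\lambda^{3m}$.
\end{theorem}

We fix notation for the proof. Let $g$ be the least common multiple of the minimal polynomials of $\lambda$ and $\lambda^{-1}$. Let $\Psi$ be multiplication by $T$ on the lattice $\Lambda=\ZZ[T]/(g)$. It is a semisimple automorphism. Write $\Lambda_\RR=\RR x \oplus \RR y \oplus W$, where $\Psi x=\lambda x$, $\Psi y=\lambda^{-1}y$ and $\Psi W=W$, and decompose vectors as $\xi=p(\xi)x+q(\xi)y+\xi_W$. Give $W$ a Euclidean norm for which $\Psi$ is a normal operator. Put
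$$
\Omega=\{\xi : 1<p(\xi)<2, \ 1<q(\xi)<2, \ |\xi_W|<1\}, \qquad J=\int_\Omega \xi \otimes \xi \, d\xi.
$$
Let $\langle \, , \rangle$ be the inner product on $\Lambda_\RR$ dual to the positive definite tensor $J$, and let $\dagger$ denote adjoints for it. By the symmetry of $\Omega$, the space $W$ is orthogonal to $x$ and $y$, and $\Psi$ is still normal on $W$. The coefficient of $x \otimes y$ in $J$ is positive, so
$$
\beta=-\langle x,y \rangle \quad \text{and} \quad \gamma=\beta^{-1}\langle x,x \rangle \langle y,y \rangle-\beta
$$
are positive. Finally put $\Theta=\Psi^m$ and $t=\lambda^m$.

\begin{lemma} \label{lemma.operator}
There are operators $A=A_m$ on $\Lambda_\RR$ such that $A+\Theta A^\dagger=\Theta^{-1}+\Theta^2$ and
$$
t^{-1}\langle A\xi,\eta \rangle \longrightarrow \gamma \, q(\xi)p(\eta) \quad \text{as } m \to \infty.
$$
\end{lemma}

\begin{proof}
On $W$ take $A=\Theta^\dagger+\Theta^{-1}-\Theta(\Theta^\dagger)^{-1}$. Expanding gives the identity. The last term is an orthogonal operator by normality, and the first two are $o(t)$ because $\lambda$ is bi-Perron. On $\RR x \oplus \RR y$ take
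$$
A=(t+t^{-1}-1)+\beta^{-1}S, \qquad S\xi=t\langle y,\xi \rangle x-\langle x,\xi \rangle y.
$$
On this plane $\Theta+\Theta^{-1}=t+t^{-1}$ and $\Theta S^\dagger=-S$, which gives the identity. The limit is $\langle \xi,\eta \rangle+\beta^{-1}\langle y,\xi \rangle \langle x,\eta \rangle$. This equals $\gamma q(\xi)p(\eta)$, as one checks on the basis $x,y$.
\end{proof}

\begin{lemma} \label{lemma.graph}
For all large $m$ there is a nonempty finite directed graph $\Gamma$, possibly with loops and multiple edges, whose vertices $v$ carry labels $c_v \in \Lambda \cap \RR_{>0}\Omega$ satisfying
\begin{equation} \label{eqn.graph}
\Theta^{-1}c_v+\Theta^2c_v=\sum_{v \to v'}c_{v'}+\Theta \sum_{v' \to v}c_{v'}.
\end{equation}
\end{lemma}

\begin{proof}
A quadratic form which is nonnegative on $\Omega$ and has integral zero must vanish. Hence $J$ is interior to the convex cone generated by the tensors $\xi \otimes \xi$ with $\xi \in \Omega$. It is then interior to the cone generated by finitely many of them, and this persists under small perturbations. So for large $D$, the finite set $\cC=\Lambda \cap D\Omega$ generates $\Lambda$ and has weights $n_c>0$ with $J=\sum_{c \in \cC} n_c \, c \otimes c$. Equivalently,
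\begin{equation} \label{eqn.frame}
\xi=\sum_{c \in \cC} \nu(\xi)_c \, c \quad \text{for all } \xi, \text{ where } \nu(\xi)_c=n_c\langle \xi,c \rangle.
\end{equation}
Call $(\mu,\mu') \in \mathbb{N}^\cC \times \mathbb{N}^\cC$ a {\it pattern} for $c \in \cC$ if
$$
\Theta^{-1}c+\Theta^2c=\sum_{c'}\mu_{c'}c'+\Theta\sum_{c'}\mu'_{c'}c'.
$$
We claim that if first $D$ and then $m$ are taken large, then $(\nu(Ac),\nu(A^\dagger c))$ is a convex combination of patterns for $c$.

Write $A^\dagger c$ as a convex combination of lattice points $A^\dagger c+\epsilon$, with $\epsilon$ bounded independently of $D$ and $m$. By Lemma \ref{lemma.operator},
$$
(Ac-\Theta\epsilon)+\Theta(A^\dagger c+\epsilon)=\Theta^{-1}c+\Theta^2c,
$$
so $Ac-\Theta\epsilon$ is a lattice point too. It is enough to prove the claim for the pairs $(\nu(Ac-\Theta\epsilon),\nu(A^\dagger c+\epsilon))$. For $c' \in \cC$, the numbers $t^{-1}\langle Ac,c' \rangle$ and $t^{-1}\langle A^\dagger c,c' \rangle$ have limits at least $\gamma D^2$. The numbers $t^{-1}\langle \Theta\epsilon,c' \rangle$ and $t^{-1}\langle \epsilon,c' \rangle$ are $O(D)$, uniformly in $m$. We can therefore fix $D$ so that all entries of these pairs tend to $+\infty$ with $m$.

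Since $\ZZ^\cC \to \Lambda$ is onto, the integral points in the fibre of $\RR^\cC \to \Lambda_\RR$ over a lattice point form a coset of a fixed lattice of full rank. Each point of such a fibre is thus a convex combination of integral points of the fibre at a distance bounded independently of $m$. Apply this to both members of the pair, using (\ref{eqn.frame}). For large $m$ the integral points obtained are nonnegative, and the claim follows.

Multiply the coefficients of the convex combination for $c$ by $n_c$. This gives finitely many numbers $N(c,\mu,\mu') \geq 0$, not all zero, such that for all $c,c' \in \cC$,
\begin{equation} \label{eqn.match}
\sum_{\mu,\mu'} N(c,\mu,\mu')\,\mu_{c'}=\sum_{\mu,\mu'} N(c',\mu,\mu')\,\mu'_{c}.
\end{equation}
Indeed, both sides equal $n_cn_{c'}\langle Ac,c' \rangle$. These equations are linear and homogeneous with integer coefficients, so they have a nonzero solution in nonnegative integers, which we again call $N$. Take $N(c,\mu,\mu')$ vertices with label $c$ and pattern $(\mu,\mu')$. Give each of them $\mu_{c'}$ outgoing and $\mu'_{c'}$ incoming half-edges marked $c'$. By (\ref{eqn.match}), the outgoing half-edges marked $c'$ at vertices labelled $c$ can be paired with the incoming half-edges marked $c$ at vertices labelled $c'$. The resulting graph satisfies (\ref{eqn.graph}).
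\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.thick}]
Form the quiver with vertices $(v,i)$, for $v \in \Gamma$ and $i \in \ZZ$, and with arrows
$$
(v,i) \to (v',i+1) \to (v,i+3)
$$
for each edge $v \to v'$ and each $i$. It is the repetition of its full acyclic subquiver on $0 \leq i \leq 2$, and $(v,i)^+=(v,i+3)$. Let $Z$ be a connected component of this subquiver. By (\ref{eqn.graph}), the function $(v,i) \mapsto \Theta^ic_v$ is additive on meshes. Hence so are the positive functions
$$
a(v,i)=t^ip(c_v), \qquad b(v,i)=t^{-i}q(c_v).
$$
Their ratio grows by a factor of at least $t^2/4$ along each arrow. It only remains to prove that $\rho(Z)=t^3$.

The functions $a$ and $b$ show that $t^{\pm 3}$ are eigenvalues of the Coxeter transformation of $Z$. So $Z$ is wild and $s=\rho(Z)^{1/3} \geq t$. By Section \ref{sec.curves}, there is a positive additive function $r$ on $\ZZ Z$ with $r(z^+)=s^3r(z)$. The ratio $r(v,i)/(s^ip(c_v))$ is periodic in $i$, so it attains a maximum. The mesh starting at a point $(v,i)$ where it does so gives the first inequality in
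\begin{align*}
(s^{-2}+s)p(c_v) &\leq s^{-1}\sum_{v \to v'}p(c_{v'})+\sum_{v' \to v}p(c_{v'}) \\
&\leq t^{-1}\sum_{v \to v'}p(c_{v'})+\sum_{v' \to v}p(c_{v'})=(t^{-2}+t)p(c_v).
\end{align*}
For $t \geq 2$ this forces $s=t$.
\end{proof}

\section{The main theorems}
In this section we prove Theorems \ref{thm.list} and \ref{thm.main}. We begin with the coordinate rings.

\begin{prop} \label{prop.projective}
The curves listed in Theorem \ref{thm.list} are projective.
\end{prop}

\begin{proof}
Case (1) is well known \cite{RV}. In $\sH^-(Q)$, the sequence $(\tau^{-i}kQ)$ is ample by (\ref{eqn.res}) and the vanishing which precedes it.

For $\sH^+(Q)$, take a rational class $\alpha \in \cK_0$ and an integer $N>0$ with $N\Phi^h\alpha-\alpha \in \cK_h$. After scaling $\alpha$, Lemma \ref{lemma.levels}(2) gives an exact sequence $0 \to A \to B \to C \to 0$ whose terms have levels $0,h,h$, with $[A]=\alpha$ and $[B]=N\Phi^h\alpha$. Consider the pairs $(M,M')$ of regular modules of class $N\alpha$ such that $\Ext^1(M,\tau^hM')=0$ and $M$ embeds in $(\tau^hM')^N$ with regular cokernel. They form an open set, since $\Hom(M,\tau^hM')$ has constant dimension where $\Ext^1$ vanishes. This set contains $(A^N,\tau^{-h}B)$, so by irreducibility it contains some pair $(M,M')$ together with $(M',M)$. Put $\cO=M \oplus M'$ and $\sigma=\tau^h$. The hypotheses of Lemma \ref{lemma.ample} follow from Lemma \ref{lemma.levels}(3) and (\ref{eqn.limit}).

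In case (2) we adapt \cite{Po2}. Acting by $SL_2(\ZZ)$, we may assume that the conjugate $\theta'$ of $\theta$ exceeds $\theta$. Put $p=\deg-\theta\rk$ and $q=\theta'\rk-\deg$. Some product $\sigma$ of the twists in Example \ref{example.elliptic} and a shift preserves $\sC^\theta$, multiplies $p$ by a unit $\lambda>1$, and multiplies $q$ by $\lambda^{-1}$. A stable object $L$ of $\sC^\theta(E)$ with $q(L)>0$ is a bundle, and the bundles $L(-n)$ satisfy (\ref{eqn.ellvan}). Choose such an object $\cO$ with $p(\cO)q(\cO)$ so large that
$$
N=\dim\Hom(\cO,\cO(1))=p(\cO)q(\cO)\frac{\lambda-\lambda^{-1}}{\theta'-\theta}>\lambda.
$$
The cone $C$ of the canonical map $\cO \to \cO(1)^N$ is a shift of the inverse twist of $\cO$ in $\cO(1)$. So it is a stable object of $\sC^\theta(E)$ or of $\sC^\theta(E)[1]$. Since $p(C)>0$, it lies in $\sC^\theta(E)$, and $q(C)=(N/\lambda-1)q(\cO)>0$. Thus Lemma \ref{lemma.ample} applies. By adjunction it also applies to the induced sequence in $\sC^\theta(E,G)$.
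\end{proof}

For these coordinate rings $\dim B_n=\chi(\cO(-n),\cO)$ for $n \gg 0$, which gives the growth asserted in the introduction.

A smooth curve is {\it numerically finite} if $K_0$ modulo the radical of $\chi$ is finitely generated. It is enough for this group to have finite rank $r$, because pairing with $r$ independent classes then embeds it in $\ZZ^r$. For $U \in \sX$, let $\langle U \rangle_l$ be the class of summands of those objects of $D^b(\sX)$ which have an $l$-step filtration by finite sums of shifts of $U$. The next lemma is a bounded form of the Riemann--Roch theorem for dg algebras \cite{Sh}.

\begin{lemma} \label{lemma.trace}
The dimension of the span of the functions $\chi(M,-)$, for $M \in \langle U \rangle_l$, is bounded in terms of $l$ and the dimension of $\mathcal{E}=\Ext^*(U,U)$.
\end{lemma}

\begin{proof}
We use twisted complexes over the minimal $A_\infty$-structure on the Ext-category of $\sX$ \cite[Section 3]{Se}. The object $M$ is the image of an idempotent endomorphism of a twisted complex $(V \otimes U,\delta)$. Here $V$ is a finite-dimensional graded space, and $\delta \in \End(V) \otimes \mathcal{E}$ is strictly triangular for an $l$-step filtration of $V$. Represent the idempotent by a cocycle $\pi \in \End(V) \otimes \mathcal{E}$. For $N \in \sX$, the integer $\chi(M,N)$ is the supertrace of the chain map
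$$
\phi \longmapsto \sum_{0 \leq i,j<l} \pm \, m_{i+j+2}(\phi,\delta^{\otimes i},\pi,\delta^{\otimes j})
$$
on the finite-dimensional complex $V^* \otimes \Ext^*(U,N)$. Multiply together the $\End(V)$-factors of $\delta^{\otimes i} \otimes \pi \otimes \delta^{\otimes j}$, and take traces over the even and odd parts of $V$. This gives two elements of $\mathcal{E}^{\otimes (i+j+1)}$. Let $v(M)$ be the list of these elements for all $i,j<l$. The signs above depend only on parities of degrees in $V$, $\mathcal{E}$ and $\Ext^*(U,N)$. Hence $\chi(M,N)$ is a linear function of $v(M)$ whose coefficients depend only on $N$. The vectors $v(M)$ lie in a space of bounded dimension.
\end{proof}

\begin{cor} \label{cor.numfin}
A smooth projective curve is numerically finite.
\end{cor}

\begin{proof}
We use a truncation argument like that of \cite[Section 4]{BV}. Let $\sX=\cohproj B$, and let $\cO$ be the image of $B$. By coherence, $\operatorname{Tor}^B_1(k,k)$ and $\operatorname{Tor}^B_2(k,k)$ lie in degrees at most some $e$. Let $M$ be a coherent module and $n \gg 0$. The Tor sequence of $0 \to M_{\geq n} \to M \to M/M_{\geq n} \to 0$ shows that $M_{\geq n}$ has generators and relations in degrees $n,\dots,n+e$. Since $\sX$ is hereditary, the cokernel of a map is a summand of its cone. So any finite set of objects lies in $\langle U(-n) \rangle_2$ for some $n$, where $U=\bigoplus_{i=0}^e \cO(-i)$. The bound in Lemma \ref{lemma.trace} does not depend on $n$.
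\end{proof}

For a set $S$ of points of an orbifold curve $\mathbb{X}$, let $\coh_S \mathbb{X}$ be the additive hull of the vector bundles, the torsion sheaves supported off $S$, and the objects $T[-1]$ with $T$ torsion and supported on $S$. A {\it tube} is the category of nilpotent representations of an oriented cycle.

\begin{prop} \label{prop.hearts}
A numerically finite smooth curve $\sX$ is equivalent to a tube, to some $\coh_S \mathbb{X}$, to some $\sC^\theta(E,G)$ with $\theta$ irrational, or to some $\sH^\pm(Q)$.
\end{prop}

\begin{proof}
Van Roosmalen's theorem \cite{vR} applies to connected, numerically finite hereditary categories with Serre duality. It gives $D^b(\sX) \simeq D^b(\mathsf{A})$, where $\mathsf{A}$ is a tube, the module category of a finite acyclic quiver, or the category of coherent modules over a hereditary order on a smooth projective curve. Categories of the last kind are the $\coh \mathbb{X}$ \cite{CI}.

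Each indecomposable $M$ lies in $\sX[\delta(M)]$ for a unique integer $\delta(M)$, and $\delta(\tau M)=\delta(M)$. Write $M \preceq N$ if $\Hom(M,\tau^iN) \neq 0$ for some $i$. Since $\sX$ is hereditary,
\begin{equation} \label{eqn.degree}
M \preceq N \quad \Longrightarrow \quad \delta(M) \leq \delta(N) \leq \delta(M)+1.
\end{equation}
Any two indecomposables of a tube satisfy $M \preceq N$, so $\delta$ is constant on tubes. This settles the case where $\mathsf{A}$ is a tube.

Suppose $\mathsf{A}=\md kQ$. If $Q$ were Dynkin, a power of $\tau$ would act on objects as a nonzero shift, which is impossible. If $Q$ is Euclidean, we may replace $\mathsf{A}$ by some $\coh \mathbb{X}$ \cite{GL}. Let $Q$ be wild. The two ends of an arrow of $\ZZ Q$ are related by $\preceq$ in both directions, so we may assume $\delta=0$ on $\cV$. Any two regular indecomposables satisfy $R \preceq R'$, because $\chi(R,\tau^nR')>0$ for $n \gg 0$. So $\delta$ is constant on $\cR$, and by (\ref{eqn.degree}) its value is $0$ or $1$. This gives $\sH^-(Q)$ or a shift of $\sH^+(Q)$.

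Suppose $\mathsf{A}=\coh \mathbb{X}$. If $\delta$ is constant on bundles, then (\ref{eqn.degree}) shows that $\sX$ is a shift of some $\coh_S \mathbb{X}$. This is the case when $\deg \omega_{\mathbb{X}} \neq 0$, since then any two indecomposable bundles satisfy $M \preceq N$. Otherwise $\mathsf{A}=\coh^G E$, and $\tau$ is the twist by a generator of the character group of $G$. Hence
\begin{equation} \label{eqn.average}
\sum_{i=1}^{|G|}\chi(M,\tau^iN)=\rk M \deg N-\deg M \rk N,
\end{equation}
so $M \preceq N$ whenever $M$ has smaller slope than $N$. After a shift, there is thus a $\theta \in \RR \cup \{\infty\}$ with $\delta=-1$ on slopes below $\theta$ and $\delta=0$ on slopes above $\theta$. If $\theta$ is irrational, then $\sX=\sC^\theta(E,G)$. If not, an autoequivalence from Example \ref{example.elliptic} moves $\theta$ to $\infty$, and $\delta$ becomes constant on bundles.
\end{proof}

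\begin{proof}[Proof of Theorem \ref{thm.list}]
By Proposition \ref{prop.projective}, Corollary \ref{cor.numfin} and Proposition \ref{prop.hearts}, it remains to exclude tubes, nonempty sets $S$ and nonquadratic $\theta$. In $\sX=\cohproj B$, every object is a quotient of a finite sum of objects $\cO(n)$.

In the first two cases, $\sX$ contains a tube which receives no nonzero maps from other indecomposables. The indecomposable summands of the $\cO(n)$ in this tube have endomorphism rings of bounded dimension, and hence bounded length. So they cannot generate its objects of large Loewy length.

In the third case, the shift functor commutes with $\tau$ and so preserves the form (\ref{eqn.average}). It therefore acts on rank and degree by an element of $SL_2(\ZZ)$ preserving the half-plane $\deg>\theta\rk$. As $\theta$ is not quadratic, this element is the identity. The summands of the $\cO(n)$ then have only finitely many slopes, and none of them maps nontrivially to a semistable bundle of slope slightly greater than $\theta$.
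\end{proof}

\begin{lemma} \label{lemma.elliptic}
If $d \geq 3$ and $\theta \in \QQ(\sqrt{d^2-4})$ is irrational, then $\sC^\theta(E,G) \sim \PP^1_d$.
\end{lemma}

\begin{proof}
Induction and restriction give $\sC^\theta(E,G) \sim \sC^\theta(E)$. Pullback and pushforward along an isogeny $E' \to E$ of degree $n$ preserve semistability, and they multiply slopes by $n$ and $1/n$. So $\sC^{n\theta}(E') \sim \sC^\theta(E)$. Modulo scalars, the group $GL_2^+(\QQ)$ is generated by these scalings and $SL_2(\ZZ)$. It acts transitively on the irrational elements of a real quadratic field, because such a field has elements of negative norm. Hence $\sC^\theta(E,G) \sim \sC^{\theta_d}(E')$ for some $E'$, where $\theta_d=-2d/(d-2+\sqrt{d^2-4})$.

Chan and Nyman \cite[Section 5]{CN} construct, on any elliptic curve, a helix of stable bundles for the $d$-Kronecker quiver whose slopes decrease to $\theta_d$ in the negative direction. By (\ref{eqn.ellvan}) and Proposition \ref{prop.helixmap}, it defines a finite morphism $\sC^{\theta_d}(E') \to \PP^1_d$.
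\end{proof}

\begin{lemma} \label{lemma.necessary}
If $\sH^-(Q) \sim \sH^-(Q')$, then $\rho=\rho(Q)$ and $\rho'=\rho(Q')$ are commensurable.
\end{lemma}

\begin{proof}
Let $f:\sH^-(Q) \to \sH^-(Q')$ be finite, and put $L_n=f^*\tau^n kQ'$. By Corollary \ref{cor.rank}, $q(L_n)=C\rho'^{-n}$ with $C>0$. Since $f^*$ is linear on Grothendieck groups, $|p(L_n)|=O(\rho'^n)$. For $n \gg 0$ we have
$$
\Hom(kQ,L_n) \cong \Ext^1(\tau^nkQ',f_*\tau kQ)^*=0,
$$
so $L_n$ has no regular summand. Choose $m(n)$ with $\rho^{m(n)} \leq \rho'^n<\rho^{m(n)+1}$. Then $q-p$ is bounded on the objects $\tau^{-m(n)}L_n$. But $q-p$ is positive on $\cV$, and tends to infinity at both ends of each of its finitely many $\tau$-orbits. So these objects fall into finitely many isomorphism classes. Evaluating $q$ on two isomorphic ones gives $\rho^{m(n)-m(n')}=\rho'^{\,n-n'}$ with $n>n'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
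Part (2) follows from Section \ref{sec.curves} and Theorem \ref{thm.thick}, once we note that the square of a real quadratic unit greater than one is bi-Perron. (If the fundamental unit $\epsilon$ of $\QQ(\theta)$ has norm $-1$, its conjugate is $-\epsilon^{-1}$. It is customary to count such units as bi-Perron too, and (2) is to be read in this way; squaring removes the distinction.)

For (1), suppose $\rho(Q_1)$ and $\rho(Q_2)$ have a common power $\lambda$. By Theorem \ref{thm.thick}, there is a quiver $Z$, with $\rho(Z)$ a power of $\lambda$, to which Theorem \ref{thm.helix} applies for both $Q_1$ and $Q_2$. Thus
$$
\sH^+(Q_1) \sim \sH^-(Z) \sim \sH^+(Q_2).
$$
So all curves $\sH^+(Q)$ in one commensurability class are equivalent. Passing to opposite categories, the same is true of the curves $\sH^-(Q)$, and the displayed relation joins the two families.

By Lemma \ref{lemma.elliptic} and Pell's equation, each curve of type (2) is equivalent to a line $\PP^1_d$ with $\QQ(\theta)=\QQ(\sqrt{d^2-4})$. The growth rate $\frac14(d+\sqrt{d^2-4})^2$ of this line is a unit of $\QQ(\theta)$, so it is commensurable with the fundamental unit. A curve of type (1) is finite over its coarse curve by extension and restriction of scalars for the hereditary order, and hence is finite over $\PP^1$. This proves sufficiency.

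For necessity, we may now assume that each of the two curves is $\coh \PP^1$ or some $\sH^-(Q)$. Corollary \ref{cor.rank}, applied to the rank of a sheaf, shows that $\coh \PP^1 \not\sim \sH^-(Q)$. The remaining case is Lemma \ref{lemma.necessary}.
\end{proof}

\section{An application: finite covers of $\PP^1_d$}
We finish by proving Corollary \ref{cor.lines}. The curves listed there cover $\PP^1_d$ by Theorem \ref{thm.main}, since any two units of $\mathbb{F}$ greater than one are commensurable.

Conversely, let $f:\sX \to \PP^1_d$ be finite with $\sX$ smooth, and let $T \in \PP^1_d$ be the Kronecker algebra. Every object of $D^b(\PP^1_d)$ lies in $\langle T \rangle_2$. Every object of $\sX$ is the cokernel of a map $f^*N_1 \to f^*N_0$, and so lies in $\langle f^*T \rangle_4$. By Lemma \ref{lemma.trace}, $\sX$ is numerically finite, and Proposition \ref{prop.hearts} applies. Corollary \ref{cor.rank} excludes tubes, using length, and the categories $\coh_S \mathbb{X}$, using rank.

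Suppose $\sX=\sC^\theta(E,G)$, and apply Corollary \ref{cor.rank} to $\ell=\deg-\theta\rk$. The values of $\ell \circ f^*$ span a nonzero $\QQ$-subspace of $\QQ+\QQ\theta$ which is stable under multiplication by the irrational number $\rho(\PP^1_d)$. This subspace must be all of $\QQ+\QQ\theta$. Hence $\rho(\PP^1_d) \in \QQ+\QQ\theta$, and $\theta \in \mathbb{F}$.

Finally, suppose $\sX=\sH^\pm(Q)$. By Theorem \ref{thm.main}, a power of $\rho=\rho(Q)$ is a unit of $\mathbb{F}$. Every conjugate of $\rho$ is therefore an eigenvalue of $\Phi$ of modulus $\rho^{\pm 1}$, and so equals $\rho^{\pm 1}$. Thus $\rho$ is quadratic, and $\rho \in \mathbb{F}$. \qed

\end{document}
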